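\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\XX}{\mathbb X}
\newcommand{\X}{\mathcal X}
\newcommand{\A}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\jj}{\mathbf j}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Dynamics and stability of interacting filaments]{Dynamics and stability of interacting vortex filaments of both signs for the Gross-Pitaevskii equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

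\begin{document}

\begin{abstract}
We study the three-dimensional Gross-Pitaevskii equation
\[
i\p_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0,\qquad \psi:\R\times\R^3\to\C,
\]
near a finite family of nearly parallel vortex filaments, periodic along their axis. We prove that for every choice of degrees $\pm1$, and for all well-prepared data in the whole space, the filaments obey the Klein-Majda-Damodaran system until its first collision. This was known only for filaments of the same sign in a cylinder of bounded cross-section. We then study the stability of the helical configurations for which D\'avila, del Pino, Medina and Rodiac constructed traveling waves. In an explicit range of speeds, any number of interacting helices is stable for all time under perturbations with the period of the bundle. The helices surrounding a filament of opposite sign are stable for all time under symmetric perturbations. Without these restrictions the first family is unstable from eight helices on, and the second is always unstable. With opposite signs the energy is not bounded below near the filaments. The proofs rest on a barrier against reconnection, inside which a sharp lower bound is recovered.
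\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the motion of interacting vortex filaments in the Gross-Pitaevskii equation
\begin{equation}\label{GP}
i\p_t\psi+\Delta\psi+(1-|\psi|^2)\psi=0\quad\text{in }\R\times\R^3,
\end{equation}
the basic model of a superfluid. A filament is a curve on which $\psi$ vanishes and around which its phase winds. The simplest one is straight. It is given by the standard vortex $w=\rho(r)e^{i\theta}$, which solves $\Delta w+(1-|w|^2)w=0$ in $\R^2$. A thin curved filament is expected to move by binormal curvature. Jerrard \cite{J} proved this for rings, and del Pino, Juneman, Musso and Wei \cite{dPJMW} recently constructed solutions following any smooth closed embedded binormal flow. Traveling rings and helices were found in \cite{BOS,Ch}.

For nearly parallel filaments, mutual interaction competes with curvature. If the filaments are graphs $z\mapsto f_j(t,z)\in\C$ with degrees $d_j=\pm1$, the predicted law is the Klein-Majda-Damodaran system \cite{KMD}
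\begin{equation}\label{KMD}
id_j\p_tf_j+\p_{zz}f_j+2\sum_{k\ne j}d_jd_k\frac{f_j-f_k}{|f_j-f_k|^2}=0,\qquad j=1,\dots,n.
\end{equation}
It was studied in \cite{KPV,BM}. Much of its interest lies in opposite degrees, for which it describes the Crow instability \cite{Crow} and the approach to reconnection.

Two rigorous links between \eqref{GP} and \eqref{KMD} are the starting point of this work. Building on Contreras-Jerrard \cite{CJ}, Jerrard and Smets \cite{JS} derived \eqref{KMD} for filaments of degree $+1$ in a cylinder with bounded cross-section. D\'avila, del Pino, Medina and Rodiac \cite{DPMR} worked in the whole space, where the energy is infinite. They constructed traveling waves of \eqref{GP} near the following solutions $g(z-ct)$ of \eqref{KMD}, for each $c<1$. There are $N$ helices of degree $+1$,
\begin{equation}\label{helix}
g_j(z)=a\,e^{i(z+2\pi j/N)},\qquad j=1,\dots,N,\qquad a^2=\frac{M}{1-c},
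\end{equation}
and either
\begin{itemize}
\item[(A)] $N\ge2$, $M=N-1$, and there is no other filament, or
\item[(B)] $N\ge4$, $M=N-3$, and a filament of degree $-1$ lies on the axis.
\end{itemize}
The stationary case is in \cite{DPMR0}. The system is written in \cite{DPMR} without the factor $d_j$ in front of $\p_t$, which makes no difference for these solutions. That paper records the belief that \eqref{KMD} governs filaments with general degrees, and it points out the restrictions of \cite{JS} to one sign and to finite energy. We remove both restrictions, and we then address the stability of (A) and (B).

\medskip
We use the scales of \cite{DPMR}. For small $\e>0$ set
\[
L=|\log\e|,\qquad \delta=\e\sqrt L,\qquad u(t,y,z)=\psi(t/\delta^2,\,y/\delta,\,z/\e).
\]
Here $(y,z)\in\Omega=\R^2\times\T$ with $\T=\R/2\pi\mathbb Z$, and $\nabla$, $\Delta$ act on $y\in\R^2\simeq\C$. Then \eqref{GP} becomes
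\begin{equation}\label{GPe}
i\p_tu+\Delta u+L^{-1}\p_{zz}u+\delta^{-2}(1-|u|^2)u=0\quad\text{in }\R\times\Omega .
\end{equation}
We write $(a,b)=\operatorname{Re}(a\bar b)$, $y^\perp=iy$, $\jj(u)=(iu,\nabla u)$ and $Ju=\frac12\curl\jj(u)$. For a vector field $A$,
\[
W(u)=\frac{(1-|u|^2)^2}{4\delta^2},\qquad e(u)=\frac12|\nabla u|^2+W(u),\qquad e_A(u)=\frac12|\nabla u-iAu|^2+W(u).
\]
Fix $d_1,\dots,d_n\in\{\pm1\}$ and let $D=\sum d_j$. Let $A_\infty$ be a smooth field equal to $Dy^\perp/|y|^2$ for $|y|\ge1$. The phase space is
\[
\XX=\{u\in H^1_{loc}(\Omega):\ 1-|u|^2,\ \p_zu,\ \nabla u-iA_\infty u\in L^2(\Omega)\}.
\]
On $\XX$ we define the vertical kinetic energy, the momentum and the renormalized energy by
\begin{gather*}
T_\e(u)=\frac1{2L}\int_\Omega|\p_zu|^2,\qquad P_\e(u)=\frac12\int_{\R^2}p(y)\,dy,\quad p(y)=\int_\T(iu,\p_zu)\,dz,\\
E_\e(u)=T_\e(u)+\lim_{R\to\infty}\Big(\int_{|y|<R}e(u)-\Lambda_{\e,R}\Big),\qquad \Lambda_{\e,R}=2\pi\Big(\pi D^2\log R+n\pi\log\frac1\delta+n\gamma\Big).
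\end{gather*}
The constant $\gamma$ is the core energy of $w$, recalled in the Appendix. Equation \eqref{GPe} is globally well posed in $\XX$ and conserves $E_\e$ and $P_\e$ (Lemma \ref{cauchy}).

A \emph{braid} is a map $f\in H^1(\T;\C^n)$ with $f_j(z)\ne f_k(z)$ for all $z$ and $j\neq k$. With $V(f)=-\sum_{j\ne k}d_jd_k\log|f_j-f_k|$, the corresponding quantities for \eqref{KMD} are
\[
T(f)=\frac\pi2\int_\T|f'|^2,\qquad P(f)=\frac\pi2\sum_jd_j\int_\T(if_j,f_j'),\qquad H(f)=T(f)+\pi\int_\T V(f).
\]
Let $\mu_{f_j}$ be the measure $\varphi\mapsto\int_\T\varphi(f_j(z),z)\,dz$. We measure the distance from $u$ to a vortex configuration on $f$ by the \emph{exterior excess}
\[
\X_r(u;f)=\int_{\{|y-f_j(z)|>r\ \forall j\}}e_{A_f}(u),\qquad A_f(y,z)=\sum_jd_j\frac{(y-f_j(z))^\perp}{|y-f_j(z)|^2}.
\]

\begin{definition}
A family $u_\e\in\XX$ is well prepared for a smooth braid $g$ if $T_\e(u_\e)$ is bounded, $E_\e(u_\e)\to H(g)$, and $\X_r(u_\e;g)\to0$ for every $r>0$.
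\end{definition}

Every smooth braid has such families, for instance products of standard vortices (Section \ref{data}).

\begin{theorem}\label{th1}
Let $d_1,\dots,d_n\in\{\pm1\}$ be arbitrary, and let $g$ be a smooth solution of \eqref{KMD} on $[0,T_0]\times\T$ without collisions. Let $u_\e$ solve \eqref{GPe} with data well prepared for $g(0)$. If $t_\e\in[0,T_0]$ and $t_\e\to t$, then $u_\e(t_\e)$ is well prepared for $g(t)$. In particular
\[
Ju_\e(t)\to\pi\sum_{j=1}^nd_j\,\mu_{g_j(t)}
\]
in the sense of distributions, uniformly for $t\in[0,T_0]$.
\end{theorem}

\begin{remark}\em
The theorem produces collapsing filaments. Take three filaments $e^{2\pi ij/3}\Phi(t,z)$ of degree $+1$ and one of degree $-1$ on the axis. As observed in \cite{BM}, system \eqref{KMD} then reduces to $i\p_t\Phi+\p_{zz}\Phi=0$. The solution $\Phi=1-2ie^{-it}\cos z$ first vanishes at $t=\pi/2$. So for all well-prepared data there are times $t_\e\to\pi/2$ at which $Ju_\e$ converges to four filaments that meet at two points. We prove nothing after a collision.
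\end{remark}

We turn to the helices. Let $\mathcal S$ be the set of $u\in\XX$ with the period of the bundle,
\[
u(y,z+2\pi/N)=u(y,z),
\]
and in case (B) also with $u(e^{2\pi i/N}y,z)=e^{-2\pi i/N}u(y,z)$. The flow preserves $\mathcal S$. By a \emph{motion} we mean a change of variable $y\mapsto e^{i\alpha}y+y_0$, with $y_0=0$ in case (B). Let $\Sigma$ be the set of images of $g$ under motions, and put
\[
\X_r(u;\Sigma)=\inf_{\tilde g\in\Sigma}\X_r(u;\tilde g).
\]
We equip $\XX$ with the distance
\[
d(u,v)=\|(\nabla-iA_\infty)(u-v)\|_{L^2}+\|\p_z(u-v)\|_{L^2}+\||u|^2-|v|^2\|_{L^2}+\|u-v\|_{L^2(|y|<1)}.
\]

\begin{theorem}\label{th2}
Assume $1-\sqrt3<c<1$ in case (A), and $1-\sqrt{N^2-1}<c<1$ in case (B).
\begin{itemize}
\item[(i)] If $u_\e$ solves \eqref{GPe} with data in $\mathcal S$ that are well prepared for $g$, then
\[
\lim_{\e\to0}\ \sup_{t\in\R}\ \X_s(u_\e(t);\Sigma)=0\qquad\text{for every }s>0.
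\]
\item[(ii)] For each small $\e$ there is a nonempty set $\mathcal M_\e\subset\mathcal S$ of profiles of traveling waves $v(y,z-ct)$ of \eqref{GPe}, with $\sup_{v\in\mathcal M_\e}\X_s(v;\Sigma)\to0$ for every $s>0$. This set is orbitally stable. That is, for $v\in\mathcal M_\e$ and $\sigma>0$ there is $\sigma'>0$ such that, if $u(0)\in\mathcal S$ and $d(u(0),v)<\sigma'$, then for every $t\in\R$ some motion brings $u(t)$ within distance $\sigma$ of $\mathcal M_\e$.
\end{itemize}
\end{theorem}

In the variables of \eqref{GP} these waves have speed $c\,\e|\log\e|$, as in \cite{DPMR}. We do not prove that $\mathcal M_\e$ is a single orbit, or that it contains the solution built there. The range of speeds in case (A) does not depend on $N$, whereas a planar polygon of $N\ge8$ vortices is unstable \cite{Hav}. In case (B), filaments of opposite signs stay close together forever without annihilating. The symmetry assumptions cannot simply be dropped.

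\begin{theorem}\label{th3}
Let $c<1$, and consider either (A) with $N\ge8$ or (B) with any $N\ge4$. There are a smooth braid $g^*$ that is not a rotated translate of $g$, solutions $u_\e$ of \eqref{GPe} with data well prepared for $g$, and times $t_\e$, such that $u_\e(t_\e)$ is, after a rotation, well prepared for $g^*$.
\end{theorem}

For the Euler equations, the counterparts of these helices were constructed in \cite{GM}. For \eqref{GP}, we know of no earlier derivation of \eqref{KMD} with opposite degrees, and of no earlier stability result for interacting helices.

\medskip
The method of \cite{JS} needs the inequality $\liminf E_\e(u_\e)\ge H(f)$ whenever the vorticity converges to a braid $f$. The difficulty is that this fails for opposite degrees. Reconnecting two opposite filaments across a gap of height $\ell$ saves energy of order $\ell L$ and costs only $O(\sqrt L)$. For $L^{-1/2}\ll\ell\ll1$ the limit vorticity is unchanged, while the energy tends to $-\infty$. In the whole space a second problem appears: if $|D|\ge2$, vortices can also lower the energy by escaping to infinity.

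We recover the inequality under the additional assumption that $\X_r$ and $T_\e$ are bounded. The reason is that a filament crossing a vertical cylinder is a two-dimensional vortex on that cylinder, and such a vortex costs too much energy. So the winding numbers of horizontal circles do not depend on the height, and \emph{every} horizontal slice carries the energy of $n$ vortices. The same idea, applied to large cylinders and to vertical planes, controls the energy and the momentum of the far field. Both $\X_r$ and $T_\e$ are continuous in time, and the lower bound improves the assumed bounds. They therefore act as a barrier that the flow cannot cross.

The other ingredients are known. The Gronwall argument of Section \ref{S4} is modeled on \cite{JS}, which extends the planar theory of \cite{CoJ,LX}; see \cite{BJS} for planar vortices of infinite energy. We use the product estimate of Sandier-Serfaty \cite{SSp} to identify the limit stress. The passage to local minimizers and their stability follows the ideas of Kohn-Sternberg \cite{KS} and Cazenave-Lions \cite{CL}.

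In Section \ref{S2} we solve the Cauchy problem and build well-prepared data. Section \ref{S3} contains the energy estimates. Theorem \ref{th1} is proved in Section \ref{S4}, and Theorems \ref{th2} and \ref{th3} in Section \ref{S5}. The Appendix states the published results on vortices that we use.

\section{Formulation of the problem}\label{S2}

\subsection{The Cauchy problem}
In this subsection $\e$ is fixed. The argument follows \cite{Ge,BS}.

\begin{lemma}\label{cauchy}
Let $u_0\in\XX$. There is a smooth $U\in\XX$, bounded with all its derivatives, such that $u_0-U\in H^1(\Omega)$. The functionals $E_\e$ and $P_\e$ are well defined and continuous on $U+H^1$. Equation \eqref{GPe} has a unique solution with $u(0)=u_0$ and $u-U\in C(\R;H^1)\cap L^{8/3}_{loc}(\R;L^\infty)$, and it conserves $E_\e$ and $P_\e$.
\end{lemma}

\begin{proof}
Extend $u_0e^{-iD\theta}$ from $\{|y|>1\}$ to an $H^1_{loc}$ map on $\Omega$, and let $U_1$ be a mollification of the extension. Then $U_1$ is bounded and differs from the extension by an $H^1$ function. Its first derivatives and $1-|U_1|^2$ lie in every $H^k$. Put $U=\chi e^{iD\theta}U_1$, where $\chi$ is smooth and radial, vanishes near $y=0$, and equals $1$ for $|y|\ge1$. Then $\Delta U$, $\p_zU$ and $1-|U|^2$ lie in every $H^k$.

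For $|y|>1$ and any map $v$ we have
\begin{equation}\label{split}
e(ve^{iD\theta})-\tfrac12|A_\infty|^2=e(v)+A_\infty\cdot\jj(v)+\tfrac12|A_\infty|^2(|v|^2-1).
\end{equation}
On large horizontal circles $U_1=|U_1|e^{i\phi}$, with $\phi$ single valued because $\nabla U_1\in L^2$. On such circles $A_\infty\cdot\jj(U_1)$ has the same integral as $(|U_1|^2-1)A_\infty\cdot\nabla\phi$, which is integrable at infinity. So $E_\e(U)$ exists. For $v\in H^1$, an integration by parts gives
\begin{equation}\label{EUv}
E_\e(U+v)-E_\e(U)=\int_\Omega\tfrac12|\nabla v|^2+\tfrac1{2L}|\p_zv|^2-(\Delta U+L^{-1}\p_{zz}U,v)+W(U+v)-W(U).
\end{equation}
By Fourier series in $z$, $p(y)$ is a quadratic form in $\p_zu(y,\cdot)$, and
\begin{equation}\label{poinc}
|p(y)|\le\int_\T|\p_zu|^2\,dz .
\end{equation}
This proves the assertions on $E_\e$ and $P_\e$.

The linear flow is the planar Schr\"odinger group composed with a unitary group in $z$. By the planar Strichartz estimates it maps $H^1(\Omega)$ into $L^{8/3}_tW^{1/3,8}_yH^{2/3}_z\subset L^{8/3}_tL^\infty$. The nonlinear and source terms in the equation for $v=u-U$ are bounded in $H^k$ by $C(1+\|v\|_\infty^2)(1+\|v\|_{H^k})$. Since $8/3>2$, the contraction principle gives local well-posedness in $H^1$ and persistence of regularity. The conservation laws follow by approximation with smooth solutions. By \eqref{EUv},
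\[
\|\nabla_{y,z}v\|_2^2+\|1-|u|^2\|_2^2\le C(1+\|v\|_2).
\]
The equation then gives $|\frac d{dt}\|v\|_2^2|\le C(1+\|v\|_2^2)$, so the solution is global.
\end{proof}

We shall use two standard local identities. The first is the conservation of mass,
\begin{equation}\label{mass}
\tfrac12\p_t|u|^2+\dv\jj(u)+L^{-1}\p_z(iu,\p_zu)=0.
\end{equation}
The second is the curl of the momentum equation. For $\varphi(t,y,z)$ smooth and compactly supported in $y$, and $Y=\nabla^\perp\varphi$,
\begin{equation}\label{jac}
\frac d{dt}\int_\Omega\varphi\,Ju=\int_\Omega\p_t\varphi\,Ju-\int_\Omega\sum_{k,l=1}^2\p_kY_l\,(\p_ku,\p_lu)-\frac1L\int_\Omega\p_zY\cdot(\p_zu,\nabla u).
\end{equation}

\subsection{Well-prepared data}\label{data}
For a braid $f$, small $s$ and large $R$, the classical expansion of the energy of point vortices reads
\begin{equation}\label{renorm}
\frac12\int_{B_R\setminus\bigcup B_s(f_j(z))}|A_f|^2\,dy=\pi D^2\log R+n\pi\log\frac1s+\pi V(f(z))+O(s+R^{-1}).
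\end{equation}
Let $g$ be a smooth braid and $U_g=\prod_j\big((y-g_j)/|y-g_j|\big)^{d_j}$. For large $|y|$ we have $U_g=e^{i(D\theta+\vartheta)}$ with $|\vartheta|+|\p_z\vartheta|+|y||\nabla\vartheta|\le C/|y|$. Take a radial cut-off $\chi$ equal to $1$ near $0$, and set
\begin{equation}\label{ansatz}
u_\e=U_g\,e^{-i(1-\chi(y/L))\vartheta}\prod_j\rho\big(|y-g_j(z)|/\delta\big).
\end{equation}
Then $\X_r(u_\e;g)\to0$ for each $r$. The energy of a slice in $B_s(g_j(z))$ is $\pi\log(s/\delta)+\gamma+O(s)+o(1)$. Moreover
\[
\int_{\R^2}|\p_zu_\e|^2\,dy=\pi|g'(z)|^2\log(1/\delta)+O(\log L).
\]
With \eqref{renorm} this shows that \eqref{ansatz} is well prepared. For the braids (A) and (B) it belongs to $\mathcal S$.

We also record how the excess depends on the braid. If $\|f-g\|_\infty\le s'-s$, then
\begin{equation}\label{comp}
\X_{s'}(u;g)\le2\X_s(u;f)+C\|f-g\|_{L^2}^2+C\delta\,\X_s(u;f)^{1/2},
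\end{equation}
with $C$ depending on $s,s'$. This follows from $|A_f-A_g|\le\sum_j|f_j-g_j|\,|y-f_j|^{-1}|y-g_j|^{-1}$.

\section{Energy estimates}\label{S3}

At fixed $\e$, all quantities estimated in this section are continuous under $H^1$ perturbations. We may therefore assume that the maps are smooth. Note that $|\log\delta|/L\to1$.

\subsection{Winding numbers}
Consider circles $\Gamma$ of length $|\Gamma|\ge\ell_0>0$; constants may depend on $\ell_0$. For a map $v$ put
\[
e_\Gamma=\int_\Gamma\tfrac12|\p_\tau v|^2+W(v),\qquad I_\Gamma=\int_\Gamma(iv,\p_\tau v).
\]
Call $\Gamma$ \emph{good} if $e_\Gamma\le\delta^{-1/4}$, and \emph{bad} otherwise. On a good circle $|v|\ge1/2$, so $v$ has a winding number $k_\Gamma$. Since $|1-|v|^2|\,|\p_\tau v|\le C\delta(|\p_\tau v|^2+W(v))$, we have
\begin{equation}\label{circ}
\begin{aligned}
&|I_\Gamma|\le C(|\Gamma|e_\Gamma)^{1/2}+C\delta e_\Gamma&&\text{always},\\
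&|I_\Gamma-2\pi k_\Gamma|\le C\delta e_\Gamma,\qquad k_\Gamma^2\le C|\Gamma|e_\Gamma&&\text{if $\Gamma$ is good},\\
&|I_\Gamma|\le C|\Gamma|^{1/2}\delta^{1/8}e_\Gamma&&\text{if $\Gamma$ is bad}.
\end{aligned}
\end{equation}

\begin{lemma}\label{wind}
Let $S$ be a disc, a planar annulus or a flat cylinder, and let $\mathcal E$ be the two-dimensional energy $\int_Se(v)$. Assume that the boundary circles satisfy $e_\Gamma\le\Lambda$, where $1\le\Lambda\le\delta^{-1/4}$. Let $k$ be the degree of $v$ on the oriented boundary of $S$. For small $\e$:
\begin{itemize}
\item[(i)] if $\mathcal E\le\delta^{-1/4}$, then $|k|\le C\mathcal E/L$;
\item[(ii)] if $S$ is a disc and $k\ne0$, then $\mathcal E\ge\pi\log(1/\delta)-\pi\log\Lambda-C$.
\end{itemize}
\end{lemma}

\begin{proof}
Extend $v$ across each boundary circle to a strip of width $c_1/\Lambda$, constant in the normal direction, with $c_1$ small. This adds at most $C$ to the energy. Apply Lemma \ref{A1} with total radius $c_1/(10\Lambda)$. Each strip contains a circle, parallel to the boundary, that misses all the discs. For a cylinder, apply the lemma to three unrolled periods, and cut along two generators one period apart that miss the discs. In every case the sum $\mathcal D$ of the absolute degrees of the discs is at least $|k|$.

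Thus $|k|\le C(\mathcal E+1)/L$, which gives (i) because $k$ is an integer. In (ii) we may assume $\mathcal E\le\pi\log(1/\delta)$. Then $1\le\mathcal D\le C$, and the lower bound in Lemma \ref{A1} gives the claim.
\end{proof}

\subsection{Size of the far field}
For $R\ge1$ let
\[
G_R(u)=\int_{|y|>R}e_{A_\infty}(u)+\frac1{2L}|\p_zu|^2 .
\]

\begin{lemma}\label{far}
For each $K\ge1$ there are $\eta_\e\to0$ such that, if $u\in\XX$, $R\ge1$ and $G_R(u)\le K$, then
\begin{gather}
\Big|E_\e(u)-T_\e(u)+\Lambda_{\e,R}-\int_{|y|<R}e(u)-\int_{|y|>R}e_{A_\infty}(u)\Big|\le\eta_\e\big(G_R(u)+R^{-1}\big),\label{farE}\\
\int_{|y|>R}|p(y)|\,dy\le\eta_\e G_R(u).\label{farP}
\end{gather}
\end{lemma}

\begin{proof}
Write $G=G_R(u)$ and $v=ue^{-iD\theta}$, so that $e_{A_\infty}(u)=e(v)$. On a vertical surface we use the coordinate $z'=\sqrt L\,z$. The two-dimensional energy of $v$ on that surface is then at most $\sqrt L$ times the integral of $e(v)+\frac1{2L}|\p_zv|^2$ in the original coordinates.

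\smallskip
\emph{Proof of \eqref{farE}.} The last term of \eqref{split} has integral $O(\delta G^{1/2}/R)$. It remains to bound
\[
\int_R^\infty\int_\T|I_{\Gamma(s,z)}|\,dz\,\frac{ds}s,
\]
where $\Gamma(s,z)$ is the circle $|y|=s$ at height $z$. Let $q(s)$ be the integral of $e(v)+\frac1{2L}|\p_zv|^2$ over the cylinder $|y|=s$, so that $\int_R^\infty q=G$.

Suppose $q(s)\le c_2\sqrt L$, with $c_2$ small. By Lemma \ref{wind}(i), all good circles $\Gamma(s,z)$ have the same winding number $k$. Choose $z_0$ such that $\Gamma(s,z_0)$ is good and $\int_{|y|>R}e(v(\cdot,z_0))\,dy\le K$. By Lemma \ref{wind}(i) on annuli, every good circle $\Gamma(s',z_0)$ with $s'>R$ has winding number $k$. Each of them has energy at least $k^2/(Cs')$, and the bad radii have finite measure. Hence $k=0$. By \eqref{circ}, these values of $s$ contribute at most $C\delta^{1/8}G$.

The other values of $s$ have measure at most $CG/\sqrt L$. By the first line of \eqref{circ} and the Cauchy-Schwarz inequality, they contribute at most $CL^{-1/4}G$.

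\smallskip
\emph{Proof of \eqref{farP}.} The number $p(y)$ is $I_\Gamma$ for the vertical circle over $y$. In the coordinate $z'$ this circle has length $2\pi\sqrt L$, and $\int_{|y|>R}e_\Gamma\,dy\le\sqrt L\,G$. Let $k(y)$ be its winding number if it is good, and $0$ otherwise. By \eqref{circ},
\[
\int_{|y|>R}|p-2\pi k|\le C\delta^{1/8}LG,\qquad\int_{|y|>R}k^2\le CLG .
\]
Let $q_1(y_2)$ be the integral of $e(v)+\frac1{2L}|\p_zv|^2$ over the part of the plane $\{y_2=\text{const}\}$ lying in $\{|y|>R\}$. Define $q_2(y_1)$ in the same way. Each has integral $G$.

Suppose $q_1(y_2)\le\delta^{-1/5}$, and move from $y$ in the direction of increasing $|y_1|$. We eventually meet a vertical circle whose energy is so small that its winding number is $0$. Lemma \ref{wind}(i) gives $|k(y)|\le Cq_1(y_2)/\sqrt L$, and the same holds with $q_2(y_1)$. Where both $q_i$ are at most $\delta^{-1/5}$ we therefore have
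\[
|k|\le k^2\le Cq_1(y_2)q_2(y_1)/L,
\]
whose integral is at most $CG^2/L$. At the other points with $k\ne0$, one $q_i$ exceeds $\delta^{-1/5}$ and the other exceeds $1$. These points have measure at most $2\delta^{1/5}G^2$, so they contribute at most $C\delta^{1/10}L^{1/2}G^{3/2}$ to $\int|k|$.
\end{proof}

\subsection{The lower bound}
The next result is the core of the paper.

\begin{proposition}\label{main}
Let $g$ be a smooth braid, and let $0<r\le1$ satisfy $8r\le|g_j-g_k|$ for $j\ne k$. Let $c\in\R$, and let $u_\e\in\XX$ satisfy
\[
\X_r(u_\e;g)\le1,\qquad T_\e(u_\e)\le K,\qquad E_\e(u_\e)-cP_\e(u_\e)\le K .
\]
Along a subsequence there is a braid $f$ with $|f_j-g_j|\le r$ such that
\begin{equation}\label{conv}
Ju_\e\to\pi\sum_jd_j\mu_{f_j},\qquad\frac1L(\p_zu_\e,\nabla u_\e)\to-\pi\sum_jf_j'\mu_{f_j},\qquad P_\e(u_\e)\to P(f).
\end{equation}
Moreover, for every $s>0$,
\begin{equation}\label{lower}
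\liminf T_\e(u_\e)\ge T(f),\qquad\liminf\big(E_\e(u_\e)-T_\e(u_\e)-\X_s(u_\e;f)\big)\ge\pi\int_\T V(f).
\end{equation}
\end{proposition}

\begin{proof}
We drop the index $\e$ from $u_\e$. The radius $R$ is always so large that $|g_j|+3r<R/2$ for all $j$. Since $|A_g-A_\infty|\le C|y|^{-2}$ for $|y|>R$, the quantity $G_R(u)$ is bounded uniformly in $R$ and $\e$.

\smallskip
\emph{Step 1. Compactness.} By \eqref{poinc} we have $|P_\e|\le CL$, hence $E_\e\le CL$. Then \eqref{farE} gives
\begin{equation}\label{local}
\int_{|y|<R}e(u)+|\p_zu|^2\le C_RL .
\end{equation}
Let $\tau_\e=(\tau_\e',Ju)$ be half the three-dimensional curl of $(iu,\nabla_{y,z}u)$. By Lemma \ref{A2}, a subsequence converges, locally in the dual of the Lipschitz functions, to a divergence-free measure $\tau=(\tau',\tau_3)$. The current $\tau/\pi$ is integer rectifiable.

We have $\int_\T\tau_\e'\,dz=-\frac12\nabla^\perp p$. Take $Z\in C_c^\infty(\R^2;\R^2)$ with $Z=y^\perp/2$ on $B_R$. By \eqref{farP},
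\begin{equation}\label{PZ}
\int_\Omega Z\cdot\tau_\e'=\frac12\int_{\R^2}p\curl Z=P_\e+o(1).
\end{equation}
So $P_\e$ is bounded and $E_\e\le C$. Using \eqref{farE} again,
\begin{equation}\label{sharp}
\int_{|y|<R}e(u)\le2\pi^2n\log(1/\delta)+C_R .
\end{equation}

\smallskip
\emph{Step 2. The limit is a braid.} Let $m$ be the weak limit of the matrices $L^{-1}(\p_ku,\p_lu)$, $k,l\in\{1,2,3\}$, where $\p_3=\p_z$. We identify $m$ and $\tau$ with their densities with respect to a dominating measure. By Lemma \ref{A3} and differentiation of measures, $m(\xi,\xi)\,m(\zeta,\zeta)\ge(\tau\cdot\xi\times\zeta)^2$ almost everywhere, for all $\xi,\zeta\in\R^3$. Minimizing over $\zeta+\lambda\xi$, $\lambda\in\R$, we obtain
\begin{equation}\label{gram}
m(\xi,\xi)\,m(\zeta,\zeta)-m(\xi,\zeta)^2\ge(\tau\cdot\xi\times\zeta)^2 .
\end{equation}
Every plane contains a horizontal vector. Hence $\tau=0$ wherever $m_{11}+m_{22}=0$. In particular $\tau$ is supported in the closed tubes $|y-g_j(z)|\le r$.

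For almost every $z$, the slice of $\tau_3/\pi$ is a finite sum of Dirac masses with integer weights. Since $\tau$ is divergence free, the weights in the $j$-th tube add up to an integer $k_j$ independent of $z$. Let $\chi$ be the radial function that decreases linearly from $1$ at radius $r$ to $0$ at radius $2r$, so that $\int_{\R^2}|\nabla\chi|^2=3\pi$. Test $Ju$ against $\chi(y-g_j(z))$, and write $\jj(u)=A_g|u|^2+(iu,\nabla u-iA_gu)$. Since $\X_r(u;g)\le1$,
\[
2\pi^2|k_j-d_j|\le\tfrac12(6\pi^2)^{1/2}\sqrt2<2\pi^2 .
\]
Thus $k_j=d_j$, and $|\tau_3|$ has mass at least $2\pi^2n$.

By \eqref{gram}, $m_{11}+m_{22}\ge2|\tau_3|$. By \eqref{sharp}, the left side has mass at most $4\pi^2n$. So equality holds. Consequently almost every slice of the $j$-th tube contains exactly one point $f_j(z)$, with weight $d_j$. The horizontal block of $m$ is the identity matrix times $\pi\sum\mu_{f_j}$, and $\int_{|y|<R}W(u)=o(L)$.

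The measures $\tau$, $m_{13}$ and $m_{23}$ are absolutely continuous with respect to $\sum\mu_{f_j}$. On the $j$-th graph write $\tau=\pi d_j(\beta,1)\mu_{f_j}$ and $(m_{13},m_{23})=\pi\nu\,\mu_{f_j}$, and let $\pi q$ be the density of $m_{33}$. With $\xi\times\zeta=(\omega',\omega_3)$, inequality \eqref{gram} becomes
\[
(\omega_3-\nu\cdot\omega')^2+(q-|\nu|^2)|\omega'|^2\ge(\omega_3+\beta\cdot\omega')^2\qquad\text{for all }(\omega',\omega_3)\in\R^3 .
\]
The difference of the two sides is affine in $\omega_3$. Hence $\nu=-\beta$, and then $q\ge|\beta|^2$. In particular $\beta\in L^2(\T)$. Testing $\dv\tau=0$ against functions that are linear in $y$ on the tube gives $f_j'=\beta$. With \eqref{PZ}, this proves \eqref{conv} and the first inequality in \eqref{lower}.

\smallskip
\emph{Step 3. Convergence of the slices.} For $\varphi\in C_c^\infty(\Omega)$ put
\[
F_\e(z)=\int_{\R^2}\varphi\,Ju\,dy-\pi\sum_jd_j\varphi(f_j(z),z).
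\]
Then $\int F_\e\to0$. For Lipschitz $\zeta(z)$,
\[
\int_\T\zeta'F_\e=-\langle\tau_\e-\tau,\zeta\nabla_{y,z}\varphi\rangle=o(1)\|\zeta\|_{W^{1,\infty}} .
\]
Taking for $\zeta'$ the sign of $F_\e$ minus its mean, we get $F_\e\to0$ in $L^1(\T)$. Along a subsequence, for almost every $z$, $F_\e(z)\to0$ for all $\varphi$ in a countable dense family.

\smallskip
\emph{Step 4. Every slice carries a vortex.} Fix $j$ and a small $s>0$. We claim that
\begin{equation}\label{every}
\int_{B_s(f_j(z))}e(u(\cdot,z))\,dy\ge\pi\log(1/\delta)-C_s\qquad\text{for every }z\in\T .
\end{equation}
Let $\varrho=s/4$, and choose a smooth $h$ with $|h-f_j|\le\varrho/2$. Set $\tilde u(y,z)=u(y+h(z),z)$. By Step 2, on the collar $\{\varrho<|y|<2\varrho\}\times\T$ we have
\begin{equation}\label{collar}
\int e(\tilde u)=o(L),\qquad\int|\p_z\tilde u|^2\le CL .
\end{equation}
Let $\chi$ be smooth and radial, equal to $1$ on $B_\varrho$ and supported in $B_{2\varrho}$. By \eqref{collar} and Step 3 there is $z_0=z_0(\e)$ at which the slice of the collar has energy $o(L)$ and $\int\chi J\tilde u\,dy\to\pi d_j$. By Lemma \ref{wind}(i), the good circles $\Gamma(\sigma,z_0)$, $\varrho<\sigma<2\varrho$, share one winding number $k$. By \eqref{circ},
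\[
\int\chi J\tilde u(\cdot,z_0)\,dy=-\frac12\int_\varrho^{2\varrho}\chi'(\sigma)I_{\Gamma(\sigma,z_0)}\,d\sigma=\pi k+o(1).
\]
Thus $k=d_j$.

By Chebyshev's inequality there is a set $S\subset(\varrho,2\varrho)$, of measure at least $\varrho/2$, such that for $\sigma\in S$ the circle $\Gamma(\sigma,z_0)$ is good and both bounds \eqref{collar} hold on the cylinder $|y|=\sigma$. Stretch $z$ by a large constant $\lambda$. The two-dimensional energy of that cylinder becomes at most $\lambda\,o(L)+CL/\lambda$. By Lemma \ref{wind}(i), every good circle $\Gamma(\sigma,z)$ with $\sigma\in S$ and $z\in\T$ has winding number $d_j$.

Now fix any $z$. Let $\phi(\sigma)$ be the integral of $e(\tilde u)$ over $\Gamma(\sigma,z)$, and let $\Phi(\sigma)=\int_\sigma^{2\varrho}\phi$. Since $\int_\varrho^{2\varrho}\phi\,e^{-\Phi/8\pi}\le8\pi$, there is $\sigma\in S$ with $\phi(\sigma)\le Ce^{\Phi(\sigma)/8\pi}$. If $\Phi(\sigma)\ge\pi\log(1/\delta)$, then \eqref{every} holds. Otherwise $\phi(\sigma)\le C\delta^{-1/8}$, so the circle is good. By Lemma \ref{wind}(ii), the disc it bounds has energy at least $\pi\log(1/\delta)-\Phi(\sigma)/8-C$. Adding the energy $\Phi(\sigma)$ of the surrounding annulus proves \eqref{every}.

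By \eqref{every} we may apply Fatou's lemma in $z$. For almost every $z$, Step 3 and Lemma \ref{A2} give the hypothesis of Lemma \ref{A4} along any subsequence on which the energy of the slice is $O(L)$. Therefore
\begin{equation}\label{cores}
\liminf\int_\T\Big(\int_{B_s(f_j(z))}e(u)\,dy-\pi\log\frac s\delta-\gamma\Big)dz\ge0 .
\end{equation}

\smallskip
\emph{Step 5. The exterior.} Let $O=\{|y|<R,\ |y-f_j(z)|>s\ \forall j\}$. On $O$,
\[
e(u)=e_{A_f}(u)+A_f\cdot\xi_\e+\tfrac12|A_f|^2|u|^2,\qquad\xi_\e=(iu,\nabla u-iA_fu).
\]
By \eqref{sharp} and \eqref{cores}, $\int_Oe(u)$ is bounded, and hence so is $\int_Oe_{A_f}(u)$. Along a subsequence, $\xi_\e$ converges weakly in $L^{4/3}(O)$ to some $\xi$ with $\|\xi\|_{L^2}^2\le2\liminf\X_s(u;f)$.

Let $\varphi$ be smooth, supported in $|y|<R$, and independent of $y$ near each closed tube $|y-f_j(z)|\le s$. The convergence of $Ju$ gives $\int\nabla^\perp\varphi\cdot\xi=0$. So for almost every $z$, $\xi(\cdot,z)$ is the gradient of a single-valued function on the slice of $O$. The field $A_f$ is divergence free. Its normal component has mean zero on each boundary circle, and is $O(1)$ on the small circles and $O(R^{-2})$ on the large one. Integrating by parts and using the trace and Poincar\'e inequalities on annuli, we find
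\[
\Big|\int_OA_f\cdot\xi\Big|\le C(s+R^{-1})\|\xi\|_{L^2}.
\]
On $\{|y|>R\}$ the integrals of $e_{A_f}(u)$ and $e_{A_\infty}(u)$ differ by $O(1/R)$. Combining this with \eqref{farE}, \eqref{cores} and \eqref{renorm}, we obtain
\[
E_\e-T_\e\ge\pi\int_\T V(f)+\X_s(u;f)-C(s+R^{-1})\big(1+\X_s(u;f)^{1/2}\big)-o(1),
\]
with $C$ independent of $s$ and $R$. It follows that $\limsup\X_s(u;f)$ is bounded uniformly in $s$. Since $\X_s$ decreases with $s$, letting $s\to0$ and $R\to\infty$ proves \eqref{lower} for every fixed radius.
\end{proof}

If $u_\e$ is well prepared for $g$, the proposition applies with every small $r$, so that $f=g$. Then \eqref{conv} holds with $f=g$ for the whole family, and \eqref{lower} gives $T_\e(u_\e)\to T(g)$.

\section{The limit problem: proof of Theorem \ref{th1}}\label{S4}

Choose $r\le1$ with $8r\le|g_j-g_k|$ on $[0,T_0]\times\T$ for $j\ne k$, and let $K=1+\max_tT(g(t))$. Let $t^\e$ be the first time at which
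\begin{equation}\label{exit}
\X_{r/2}(u_\e(t);g(t))=\tfrac14\qquad\text{or}\qquad T_\e(u_\e(t))=K,
\end{equation}
and put $t^\e=T_0$ if there is none. Both quantities are continuous in $t$ and start below these thresholds. We argue along a subsequence with $t^\e\to t^*$.

If $t_\e\le t^\e$ and $t_\e\to t$, then \eqref{comp} gives $\X_r(u_\e(t_\e);g(t))\le1$ for small $\e$. Since $E_\e$ is conserved, Proposition \ref{main} applies to $u_\e(t_\e)$ with $c=0$. The bound \eqref{local} holds uniformly on $[0,t^\e]$.

\subsection{The limit filaments}
Let $\chi\in C_c^\infty(B_{3r})$ equal $1$ on $B_{2r}$. For a smooth $\R^2$-valued function $\alpha(t,z)$ we use \eqref{jac} with
\begin{equation}\label{test}
\varphi=\chi(y-g_j(t,z))\,\alpha(t,z)\cdot y .
\end{equation}
Then $\nabla Y$ is supported in the collar $2r\le|y-g_j|\le3r$, where the energy is bounded. By \eqref{local} and Lemma \ref{A2}, the right side of \eqref{jac} is bounded uniformly on $[0,t^\e]$.

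Hence the moments $\int\chi(y-g_j)\,y\,Ju_\e\,dy$, stopped at time $t^\e$, are equicontinuous in $t$ as distributions in $z$. Along a subsequence they converge uniformly in $t$. These moments determine the braid given by Proposition \ref{main}. We thus obtain a weakly continuous map $f\in L^\infty(0,t^*;H^1)$ such that \eqref{conv} and \eqref{lower} hold for $u_\e(t_\e)$ and $f(t)$ whenever $t_\e\le t^\e$ and $t_\e\to t$. Also $f(0)=g(0)$.

Put $h=f-g$, so that $|h_j|\le r$. Since $E_\e\to H(g(0))=H(g(t))$, inequalities \eqref{lower} and \eqref{comp} give $H(f)\le H(g)$ and
\begin{equation}\label{defect}
\limsup\X_{2r}(u_\e(t);g(t))\le2\big(H(g(t))-H(f(t))\big)+C\|h(t)\|_{L^2}^2 .
\end{equation}

We next show that $\jj(u_\e)\to A_f$ as distributions on $(0,t^*)\times\Omega$. Write a test field as $\zeta=\nabla\zeta_1+\nabla^\perp\zeta_2$, with $|\zeta_i|+|y||\nabla\zeta_i|\le C/|y|$. Cutting off $\zeta_1$ and $\zeta_2$ at $|y|=R$ changes $\int\zeta\cdot(\jj(u_\e)-A_f)$ by $O(1/R)+o(1)$, because $G_R$ is bounded. After the cut-off, the part with $\zeta_1$ tends to $0$ by \eqref{mass}, \eqref{local} and $\dv A_f=0$. The part with $\zeta_2$ tends to $0$ by \eqref{conv}.

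\subsection{The equation for the limit}
On the collar we have, with $A=A_g$ and $\jj=\jj(u_\e)$,
\[
(\p_ku_\e,\p_lu_\e)=A_kA_l+A_k(\jj-A)_l+A_l(\jj-A)_k+O\big(|\nabla u_\e-iAu_\e|^2+|1-|u_\e|^2|\big).
\]
The first three terms converge in distributions to $A_f\otimes A_f-(A_f-A_g)\otimes(A_f-A_g)$, and $|A_f-A_g|\le C|h|$ there.

Away from the points $f_k$, the tensor $A_f\otimes A_f-\frac12|A_f|^2I$ is divergence free. The field $Y$ is divergence free and equals $\alpha^\perp$ near $f_j$. Integrating by parts down to a small circle around $f_j$ gives
\[
-\int_{\R^2}\nabla Y:A_f\otimes A_f\,dy=2\pi d_j\,\alpha\cdot\sum_{k\ne j}d_k\frac{(f_j-f_k)^\perp}{|f_j-f_k|^2}.
\]
Take $\alpha$ compactly supported in $(0,t^*)\times\T$, integrate \eqref{jac} in time, and let $\e\to0$. The first and third terms on the right are handled by \eqref{conv} and dominated convergence. The quadratic error in the second is bounded by \eqref{defect} and Fatou's lemma. We obtain
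\begin{equation}\label{limit}
\p_tf_j=id_j\big(f_j''-\nabla_jV(f)\big)+\mathcal R_j,\qquad|\langle\mathcal R_j(t),\alpha\rangle|\le C\|\alpha\|_\infty\big(H(g)-H(f)+\|h\|_{L^2}^2\big),
\end{equation}
where $\mathcal R_j\in L^\infty(0,t^*;H^{-1})$ and the bound holds for almost every $t$ and all $\alpha\in H^1(\T)$. Without $\mathcal R_j$, this is the system \eqref{KMD}.

\subsection{Conclusion}
Let $b_j=id_j\p_tg_j=-g_j''+\nabla_jV(g)$. By Taylor's formula, if the constant $\lambda$ is large then
\[
\mathcal I(t):=-\pi\int_\T b\cdot h+\lambda\|h\|_{L^2}^2\ge H(g)-H(f)+\|h\|_{L^2}^2 .
\]
Since $h\in L^\infty H^1$ and $\p_th\in L^\infty H^{-1}$, the function $\mathcal I$ is Lipschitz. From \eqref{limit} and $\p_tb=-\p_tg''+D^2V(g)\p_tg$,
\begin{align*}
\frac d{dt}\int_\T b\cdot h&=\int_\T\p_tg\cdot\big(D^2V(g)h-\nabla V(f)+\nabla V(g)\big)+\langle\mathcal R,b\rangle,\\
\frac d{dt}\|h\|_{L^2}^2&=O(\|h\|_{L^2}^2)+2\langle\mathcal R,h\rangle .
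\end{align*}
Thus $\mathcal I'\le C\mathcal I$. As $\mathcal I(0)=0$, we conclude that $f=g$ on $[0,t^*]$.

Now \eqref{lower} shows that, whenever $t_\e\le t^\e$ and $t_\e\to t$,
\[
T_\e(u_\e(t_\e))\to T(g(t)),\qquad\X_s(u_\e(t_\e);g(t))\to0\quad\text{for all }s>0.
\]
Take $t_\e=t^\e$ and use \eqref{comp}. Neither equality in \eqref{exit} can hold for small $\e$, so $t^\e=T_0$. The initial subsequence was arbitrary, and Theorem \ref{th1} is proved. \qed

\section{The helical waves: proofs of Theorem \ref{th2} and Theorem \ref{th3}}\label{S5}

In this section $g$ is the braid (A) or (B), $b=1-c$ and $\omega=e^{2\pi i/N}$. We use the actions
\[
\A=H-cP,\qquad\A_\e=E_\e-cP_\e .
\]
They are invariant under motions. Critical points of $\A_\e$ are the profiles of traveling waves of speed $c$, and $g$ is a critical point of $\A$.

\subsection{The reduced action}
If the maps in Proposition \ref{main} belong to $\mathcal S$, the limit vorticity has the same symmetries. The helical strands of $f$ are then $f_j(z)=F(z+2\pi j/N)$ for a single $2\pi$-periodic function $F$. In case (B), moreover, the central strand is $0$ and $F(z+2\pi/N)=\omega F(z)$. We call such braids \emph{symmetric}.

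\begin{lemma}\label{coercive}
Under the assumptions of Theorem \ref{th2} there are $r_0,c_0>0$ such that every symmetric braid with $|f_j-g_j|\le r_0$ satisfies
\[
\A(f)\ge\A(g)+c_0\dist_{H^1}(f,\Sigma)^2 .
\]
\end{lemma}

\begin{proof}
After a motion, which changes $r_0$ by a constant factor, we may assume that $g$ is the point of $\Sigma$ closest to $f$ in $L^2$. Write $F=e^{iz}(a+h)$ with $h=\sum_lh_le^{ilz}$. Then $h_0$ is real and $h_{-1}=0$. In case (B) only multiples $l$ of $N$ occur.

The potential part of $\A/(N\pi)$ is
\[
-\int_\T\sum_{k=1}^{N-1}\log|F(z)-F(z+2\pi k/N)|\,dz,
\]
plus $2\int\log|F|$ in case (B). Let $m\in\{0,\dots,N-1\}$ be the residue of $l$ modulo $N$. With $\theta_k=2\pi k/N$,
\begin{equation}\label{sum}
\sum_{k=1}^{N-1}\frac{(1-\omega^{k(1+l)})(1-\omega^{k(1-l)})}{(1-\omega^k)^2}=\sum_{k=1}^{N-1}\Big(1-\frac{1-\cos l\theta_k}{1-\cos\theta_k}\Big)=N-1-m(N-m).
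\end{equation}
Expanding the logarithms and using $a^2=M/b$, we find
\begin{gather*}
\A(f)-\A(g)=N\pi^2\sum_l\big(\alpha_l|h_l|^2+\kappa_l\operatorname{Re}(h_lh_{-l})\big)+O(r_0\|h\|_{L^2}^2),\\
\alpha_l=(l+1)(l+b),\qquad\kappa_l=b\Big(1-\frac{m(N-m)}M\Big).
\end{gather*}
The mode $l=0$ contributes $2bh_0^2$, and the modes $l=\pm1$ contribute $2(1+b)|h_1|^2$. For $l\ge2$, the modes $\pm l$ give a positive definite form provided that
\begin{equation}\label{posdef}
l>b\qquad\text{and}\qquad\alpha_l\alpha_{-l}=(l^2-1)(l^2-b^2)>\kappa_l^2 .
\end{equation}
In case (A), either $m=0$ and $\kappa_l=b$, or $|\kappa_l|=b(m-1)(N-m-1)/(N-1)$. So $|\kappa_l|\le b(l-1)$, and \eqref{posdef} follows from $b^2<l(l+1)/2$. This holds for all $l\ge2$ when $b^2<3$. In case (B) we have $\kappa_l=b$ and $l\ge N$, and \eqref{posdef} follows from $b^2<N^2-1$.

Since $\alpha_l\sim l^2$ and $\kappa_l$ is bounded, the quadratic form controls $\|h\|_{H^1}^2$. It absorbs the remainder when $r_0$ is small.
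\end{proof}

\subsection{An invariant set}
Fix $r\le r_0$ as in Proposition \ref{main}, and let $K=T(g)+1$. For $\theta>0$ define
\[
\mathcal W_\e=\big\{u\in\mathcal S:\ \X_r(u;\tilde g)\le\tfrac12\text{ for some }\tilde g\in\Sigma,\ \ T_\e(u)\le K,\ \ \A_\e(u)\le\A(g)+\theta\big\}.
\]

\begin{lemma}\label{well}
If $\theta$ is small and $\e$ is small, every $u\in\mathcal W_\e$ satisfies
\begin{equation}\label{strict}
\X_r(u;\Sigma)<\tfrac14,\qquad T_\e(u)<K-\tfrac12,
\end{equation}
and $\mathcal W_\e$ is invariant under \eqref{GPe} for all $t\in\R$. Moreover, if $u_\e\in\mathcal W_\e$ and $\limsup\A_\e(u_\e)\le\A(g)$, then $\X_s(u_\e;\Sigma)\to0$ for every $s>0$.
\end{lemma}

\begin{proof}
Take any $u_\e\in\mathcal W_\e$ with $\limsup\A_\e(u_\e)\le\A(g)+\theta'$, where $0\le\theta'\le\theta$. After motions, $\X_r(u_\e;g)\le1/2$. Proposition \ref{main} and Lemma \ref{coercive} give a subsequence and a symmetric braid $f$ with $\liminf T_\e(u_\e)\ge T(f)$ and
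\[
c_0\dist_{H^1}(f,\Sigma)^2+\limsup\big(\X_s(u_\e;f)+T_\e(u_\e)-T(f)\big)\le\theta'\qquad\text{for all }s>0.
\]
For $\theta'=0$ this proves the last assertion. For $\theta'=\theta$ small, it gives with \eqref{comp}
\[
\limsup\X_r(u_\e;\Sigma)\le C\theta,\qquad\limsup T_\e(u_\e)\le T(g)+C\sqrt\theta .
\]
Arguing by contradiction, we obtain \eqref{strict}.

Along a solution, $\A_\e$ and membership of $\mathcal S$ are preserved. The functions $T_\e(u(t))$ and $\X_r(u(t);\Sigma)$ are continuous in $t$. For the second, note that $u(t)-u(0)$ is continuous in $H^1$ and that $|A_{\tilde g}|\le n/r$ outside the tubes of any $\tilde g\in\Sigma$. By \eqref{strict}, the set of times with $u(t)\in\mathcal W_\e$ is both open and closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Well-prepared data in $\mathcal S$ satisfy $\A_\e\to\A(g)$ and $T_\e\to T(g)$, so they lie in $\mathcal W_\e$ for small $\e$. Applying Lemma \ref{well} to $u_\e(t_\e)$, for arbitrary times $t_\e$, proves (i).

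For (ii), let $m_\e=\inf_{\mathcal W_\e}\A_\e$, and let $\mathcal M_\e$ be the set of minimizers. The example \eqref{ansatz} gives $m_\e\le\A(g)+o(1)$. Fix a small $\e$, and put
\[
\A^R(v)=\int_{|y|<R}\Big(e(v)+\frac1{2L}|\p_zv|^2-\frac c2(iv,\p_zv)\Big)-\Lambda_{\e,R}.
\]
By Lemma \ref{far}, if $\X_r(v;g)\le1$ and $T_\e(v)\le K$, then for all large $R$
\begin{equation}\label{tail}
|\A_\e(v)-\A^R(v)-G_R(v)|\le\tfrac12G_R(v)+R^{-1}.
\end{equation}
With \eqref{poinc}, this shows that $m_\e$ is finite.

Let $v_k$ be a minimizing sequence. After motions, $\X_r(v_k;g)\le1/2$. By \eqref{tail} and \eqref{poinc}, the sequence is bounded in $H^1_{loc}$. A subsequence converges weakly in $H^1_{loc}$, and strongly in $L^4_{loc}$, to some $v\in\mathcal S$ with $\X_r(v;g)\le1/2$ and $T_\e(v)\le K$. Using \eqref{tail} for $v_k$ and for $v$,
\[
m_\e\ge\A_\e(v)+\limsup_k\Big(\frac1{2L}\int_{|y|<R}|\nabla_{y,z}(v_k-v)|^2+\frac12G_R(v_k)\Big)-\frac32G_R(v)-\frac2R .
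\]
Let $R\to\infty$. We find first that $\A_\e(v)\le m_\e$, so that $v\in\mathcal M_\e$, and then that $d(v_k,v)\to0$. Thus every minimizing sequence has a subsequence that converges, after motions, to a minimizer.

By \eqref{strict}, a minimizer is a critical point of $\A_\e$ for compactly supported variations with the symmetries of $\mathcal S$. Averaging over the finite symmetry group shows that it is critical for all variations. So it is the profile of a traveling wave of speed $c$. Lemma \ref{well} gives $\sup_{v\in\mathcal M_\e}\X_s(v;\Sigma)\to0$.

Finally, suppose that solutions $u_k$ in $\mathcal S$ satisfy $d(u_k(0),v)\to0$ with $v\in\mathcal M_\e$. After a motion we may assume $\X_r(v;g)<1/4$. Convergence for $d$ implies convergence in $H^1_{loc}$ and convergence of $G_R$. By \eqref{tail} and \eqref{strict}, $\A_\e(u_k(0))\to m_\e$ and $u_k(0)\in\mathcal W_\e$ for large $k$. By Lemma \ref{well}, $u_k(t_k)$ is a minimizing sequence for any times $t_k$. A subsequence therefore approaches $\mathcal M_\e$ after motions, which proves orbital stability.
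\end{proof}

\subsection{Instability}
\begin{proof}[Proof of Theorem \ref{th3}]
The ansatz $f_j=e^{i(z-ct)}a_j(t)$ reduces \eqref{KMD} to an autonomous system of ordinary differential equations. The braid $g$ and its rotations form a circle of equilibria of this system. The linearization is the classical one for point vortices \cite{Hav}.

Write $a_j=\omega^j(a+h_j)$ for the helices, and fix $m$ with $2\le m\le N-2$. Consider the subspace where $(h_j)$ is a combination of $(\omega^{mj})$ and $(\omega^{-mj})$ and the central filament, if present, is not displaced. It is invariant under the linearized flow, because $\sum_j\bar h_j\omega^j=0$ there. We have
\[
2\sum_{k=1}^{N-1}\frac{1-\omega^{k(1\pm m)}}{(1-\omega^k)^2}=N-1-m(N-m),
\]
by the same computation as in \eqref{sum}. So on this subspace the linearized system is
\[
i\p_th_j=bh_j+\kappa\bar h_j,\qquad\kappa=b\Big(1-\frac{m(N-m)}M\Big).
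\]
Its eigenvalues are $\pm\sqrt{\kappa^2-b^2}$. One of them is positive when $m(N-m)>2M$. This holds for $m=\lfloor N/2\rfloor$ in case (A) with $N\ge8$, and for $m=2$ in case (B).

By the unstable manifold theorem there is a nonconstant collision-free solution $(a_j(t))$, $t\le0$, that tends to the equilibrium as $t\to-\infty$. Let $g^*_j=e^{iz}a_j(0)$ and $g^k_j=e^{iz}a_j(-k)$. The braid $g^*$ has mean zero and is not an equilibrium, so it is not a rotated translate of $g$.

By Theorem \ref{th1}, the data \eqref{ansatz} for $g^k$ evolve in time $k$ into a family that is well prepared for a rotation of $g^*$. Since $g^k\to g$ smoothly, \eqref{comp} and a diagonal argument give $k=k(\e)\to\infty$ such that this remains true and the data are well prepared for $g$.
\end{proof}

\section*{Appendix}
\setcounter{section}{1}\setcounter{lemma}{0}\setcounter{subsection}{0}
\renewcommand{\thesection}{\Alph{section}}

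\subsection{The standard vortex and the Jacobian}
The core energy is
\[
\gamma=\lim_{s\to\infty}\Big(\int_{B_s}\tfrac12|\nabla w|^2+\tfrac14(1-|w|^2)^2-\pi\log s\Big).
\]
Since $w$ is locally minimizing (see \cite{Mi}), this is the usual constant of Ginzburg-Landau theory. In the statements below, $\delta$ is small and $e(v)=\frac12|\nabla v|^2+W(v)$ involves the full gradient of $v$.

\begin{lemma}[{\cite[Theorem 4.1]{SSb}}]\label{A1}
Let $O\subset\R^2$ be open, let $\int_Oe(v)\le\delta^{-1/3}$, and let $\delta^{1/3}<\varrho<1$. There are finitely many disjoint closed discs, with radii adding up to $\varrho$, that cover the points of $O$ at distance more than $\delta$ from $\p O$ where $|v|\le1/2$. Let $\mathcal D$ be the sum of the absolute degrees of $v$ on those discs that lie in $O$ at distance more than $\delta$ from $\p O$. Then $\mathcal D\le C|\log\delta|^{-1}\int_Oe(v)$. If $\mathcal D\ne0$, then
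\[
\int_Oe(v)\ge\pi\mathcal D\Big(\log\frac{\varrho}{\mathcal D\delta}-C\Big).
\]
The constants do not depend on $O$.
\end{lemma}

\begin{lemma}[\cite{JSo,ABO}]\label{A2}
Let $O$ be a smooth bounded domain in $\R^2$ or $\R^3$, and let $\int_Oe(v_\delta)\le K|\log\delta|$. Then $\tau_\delta=\frac12\curl(iv_\delta,\nabla v_\delta)$ is bounded in the dual of $C^{0,1}_c(O)$ by a constant depending only on $K$ and $O$, and is precompact in that space as $\delta\to0$. In dimension three, every limit $\tau$ is $\pi$ times an integer rectifiable one-dimensional current of finite mass without boundary.
\end{lemma}

\begin{lemma}[{\cite[Theorem 1]{SSp}}]\label{A3}
In the three-dimensional setting of Lemma \ref{A2}, suppose $\tau_\delta\to\tau$. For all continuous compactly supported vector fields $\xi,\zeta$,
\[
\liminf\frac{\|\xi\cdot\nabla v_\delta\|_{L^2}\,\|\zeta\cdot\nabla v_\delta\|_{L^2}}{|\log\delta|}\ge\Big|\int(\xi\times\zeta)\cdot d\tau\Big| .
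\]
\end{lemma}

\begin{lemma}[\cite{CoJ,LX,AP}]\label{A4}
Let $v_\delta\in H^1(B_s;\C)$, where $B_s\subset\R^2$. Suppose that $Jv_\delta$ converges, in the dual of $C^{0,1}_c(B_s)$, to $\pm\pi$ times the Dirac mass at the center. Then
\[
\liminf\Big(\int_{B_s}e(v_\delta)-\pi\log\frac s\delta\Big)\ge\gamma .
\]
\end{lemma}

\end{document}
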